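\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{thmintro}{Theorem}
\numberwithin{equation}{section}

\def\k{\mathbf{k}}
\def\L{\mathbf{L}}
\def\Rb{\mathbf{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}

\title[Difference Galois groups in transcendence degree one]{On the computation of difference Galois groups in transcendence degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm for the Galois group of a linear difference system of any order over a finitely generated difference field of transcendence degree one. Such a field comes from an algebraic correspondence on a curve. The algorithm covers the shift, $q$-difference, Mahler and elliptic operators with algebraic coefficients, the Hecke correspondences, and the substitutions $P(z)=Q(\phi(z))$. More generally, it covers every field outside one explicit class, of which we know no member. The main step is a bound for the degree of invariant lines, obtained by estimating their area near periodic points.
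\end{abstract}

\maketitle

\section{Introduction}

The algebraic relations between the solutions of a linear difference system
$$\phi(Y)=AY,\qquad A\in\GL_n(\k),$$
are governed by its Galois group, and many transcendence proofs start by determining this group. Let $C=\overline{\Q}$. Four operators have received most of the attention:
\begin{itemize}
\item (Case S) $\phi(z)=z+1$ on $C(z)$;
\item (Case Q) $\phi(z)=qz$ on $C(z)$, where $q$ is not a root of unity;
\item (Case M) $\phi(z)=z^p$ on $C(z)$, where $p\geq2$;
\item (Case E) a translation of infinite order on an elliptic curve.
\end{itemize}
In these cases $\phi$ is a self-map of a curve, and the coefficients are rational functions on that curve. Many equations are not of this form. A recurrence may have coefficients such as $\sqrt z$. The substitution itself may be an algebraic function, as in the kernel method, or may be given by a modular equation. In all these situations the coefficients still lie in a difference field of transcendence degree one. This is the setting of the present paper.

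For order two, Cases S, Q, M and E are treated in \cite{Hen98,Hen97,Roq18,DR15} respectively. Dreyfus and Poulet \cite{DP22} reduce order three to the search for rational solutions and for factors of order one. For that search in the four cases, see \cite{Pet92,APP98,CDDM25,Com22}. The only published algorithm for arbitrary order that we know of is Feng's \cite{Fen18}. It treats Case S with rational coefficients and is modelled on Hrushovski's algorithm for differential equations \cite{Hru02}. For differential equations, algebraic coefficients are harmless, because a derivation extends to every finite extension. An automorphism does not: the shifts of $\sqrt z$ already generate an infinite extension of $C(z)$.

A finitely generated difference field $\k$ of transcendence degree one is described by two curves and two maps $\pi_1,\pi_2\colon Z\to X$, with $\phi(f)=f\circ\pi_2$. We call this a \emph{presentation} (Section~\ref{sec:pres}). We view the points of $Z$ as the edges of a directed graph on $X$. We call $\k$ \emph{wild} if both of the following conditions hold, and \emph{tame} otherwise.
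\begin{itemize}
\item[(W1)] There are an ample line bundle $L$ on $X$ and an isomorphism $\pi_1^*L\to\pi_2^*L$ whose monodromy along every cycle of the graph is a root of unity.
\item[(W2)] There is a probability measure $\mu$ on $X(\C)$, with $\pi_1^*\mu=\pi_2^*\mu$, whose support meets no cycle.
\end{itemize}

\begin{thmintro}[Theorem \ref{thm:main}]
There is an algorithm which, given a presentation of a tame field $\k$ with constants $C$, an integer $n$ and a matrix $A\in\GL_n(\k)$, returns the Galois group of $\phi(Y)=AY$ and the ideal of algebraic relations of a fundamental matrix.
\end{thmintro}

By Proposition~\ref{prop:tame}, the following fields are tame, and so are all their finitely generated algebraic difference extensions:
\begin{itemize}
\item the fields of Cases S, Q, M, E, and of any other self-map of a curve;
\item the fields of Hecke correspondences on modular and Shimura curves;
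\item the fields generated by a solution of $P(z)=Q(\phi(z))$, where $P$ and $Q$ are nonconstant polynomials;
\item the fields with $\deg\pi_1\neq\deg\pi_2$, and those whose presentation is not weakly modular in the sense of Dinh, Kaufmann and Wu \cite{DKW20}.
\end{itemize}
We know of no wild field, but we have not been able to prove that there is none. In this respect the theorem falls short of a result for all fields of transcendence degree one. The algorithm does not need to be told why $\k$ is tame, and its answer is correct whenever it stops. We make no claim about complexity.

The difficulty is to bound the degree of an \emph{invariant line}, that is, of a map $s\colon X\to\PP^{n-1}$ with $\phi(s)=As$. The classical methods use the distances between singularities along orbits, and local expansions at fixed points of $\phi$. A correspondence has branching orbits, and usually has no finite invariant set. We treat the degree as an area instead. The area measure of $s$ is invariant up to a bounded error, and it can be controlled near every cycle. The Hahn--Banach theorem then shows that finitely many of these inequalities bound the total area, unless (W2) holds. A second bound, of an arithmetic nature, is available unless (W1) holds. The use of duality is in the spirit of Sullivan's theory of foliation cycles \cite{Sul76}. The passage from invariant lines to the group follows the general pattern of \cite{CS99,Hru02,Fen18}.

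As a running example we take Landen's transformation $\phi(z)=2\sqrt z/(1+z)$, over which we show that $\phi^2(y)-z\phi(y)+y=0$ has group $\SL_2(C)$.

Section~\ref{sec:alg} contains the difference algebra that we need. Section~\ref{sec:tame} studies tame fields. The local estimates are proved in Section~\ref{sec:local} and the degree bound in Section~\ref{sec:degree}. We then treat diagonal systems in Section~\ref{sec:diag} and general systems in Section~\ref{sec:general}.

\subsection*{Notations and conventions}
We fix an embedding $C\subset\C$. Throughout, $\phi$ is a $C$-automorphism of a field $\k$ of transcendence degree one over $C$. We assume that $\k^\phi=C$, and that $\k$ is generated by finitely many elements and their images under the $\phi^i$, $i\in\Z$. Then no power of $\phi$ fixes a nonconstant element. We write $[A]$ for the system $\phi(Y)=AY$, and $A_{[j]}=\phi^{j-1}(A)\cdots A$.

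Curves are smooth, projective and connected. The curve with function field $F$ is $X_F$, and the Jacobian of $X$ is $J_X$. For a nonconstant holomorphic map $\pi$, the function $\pi_*\varphi$ is the sum of $\varphi$ over the fibres, with multiplicities. Measures are pulled back by $\int\varphi\,d(\pi^*\mu)=\int\pi_*\varphi\,d\mu$. We normalize $dd^c$ by $dd^c\log|t|=\delta_0$.

\section{Difference algebra}\label{sec:alg}

\subsection{Galois groups}
Extend $\phi$ to $\Rb=\k[U,\det U^{-1}]$ by $\phi(U)=AU$. Let $\mathfrak m$ be a maximal difference ideal of $\Rb$, and let $\L=\Rb/\mathfrak m$. The Galois group $G\subset\GL_n(C)$ of $[A]$ is the stabilizer of $\mathfrak m$ for the action $U\mapsto Ug$. We use the following facts from \cite[Chapter~1]{vdPS97}.
\begin{itemize}
\item[(F1)] Up to isomorphism, $\L$ does not depend on $\mathfrak m$, and $\Spec\L$ is a $G$-torsor over $\k$.
\item[(F2)] Suppose that $A\in H(\k)$, where $H\subset\GL_n(C)$ is an algebraic group. One can choose $\mathfrak m$ so that $U\in H(\L)$, and then $G\subset H$. For a representation $\varrho$ of $H$ on $W$, the $G$-stable subspaces of $W$ correspond bijectively to the subspaces $V\subset W\otimes\k$ with $\phi(V)=\varrho(A)V$. An $H$-stable subspace $W_0$ corresponds to $W_0\otimes\k$.
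\item[(F3)] In that situation, a character $\chi$ of $H$ is trivial on $G$ if and only if $\chi(A)=\phi(y)/y$ for some $y\in\k^*$.
\end{itemize}

By an \emph{extension} of $\k$ we mean a finitely generated difference field $(\k',\psi)$, algebraic over $\k$, such that $\psi$ restricts to $\phi^m$ for some $m\geq1$. Its field of constants is again $C$. The system $[A]$ gives the system $\psi(Y)=A_{[m]}Y$ over $\k'$.

\begin{lem}\label{lem:connected}
Over every finite extension, the Galois group of $[A_{[m]}]$ has dimension $\dim G$. Moreover, there are a finite extension $\k'$ and $T\in\GL_n(\k')$ such that $\psi(T)A_{[m]}T^{-1}$ lies in $G^0(\k')$ and has Galois group $G^0$.
\end{lem}

\begin{proof}
By (F1), $\dim G$ is the least dimension of a proper difference ideal of $\Rb$. Such an ideal extends to one over $\k'$. Conversely, an ideal $I'$ over $\k'$ gives the ideal $\bigcap_{i<m}\phi^i(I'\cap\Rb)$. Both operations preserve the dimension, which proves the first claim.

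The algebra $\L^{G^0}$ is finite and \'etale over $\k$, and stable under $\phi$. Let $\k'$ be one of its factors, and choose $m$ such that $\phi^m$ preserves it. The part $\Spec\L'$ of $\Spec\L$ above $\k'$ is a $G^0$-torsor. Since $\k'$ is a $C_1$ field and $G^0$ is connected, this torsor has a rational point $T^{-1}$ \cite[III.2.3]{Ser97}. Then $TU\in G^0(\L')$, so that $\psi(T)A_{[m]}T^{-1}\in G^0(\k')$. The Galois group of this system is contained in $G^0$ and has the same dimension.
\end{proof}

\subsection{Presentations}\label{sec:pres}
Let $K_0\subset\k$ be a finitely generated field whose images $K_i=\phi^i(K_0)$ generate $\k$. Write $K_{[a,b]}$ for the compositum of $K_a,\dots,K_b$. We call $K_0$ a \emph{presentation} if the degree $[K_{[0,j+1]}:K_{[0,j]}]$ does not depend on $j\geq0$. These degrees never increase, so $K_{[0,j]}$ is a presentation for large $j$. Their common value is Cohn's limit degree \cite{Coh65}.

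If $K_0$ is a presentation, then so is every $K_{[a,b]}$. A comparison of degrees also gives
\begin{equation}\label{eq:markov}
K_{[a,0]}\text{ and }K_{[0,b]}\text{ are linearly disjoint over }K_0\qquad(a\leq0\leq b).
\end{equation}
Put $X=X_{K_0}$, $Z_j=X_{K_{[0,j]}}$ and $Z=Z_1$. The inclusion and $\phi$ define two maps $\pi_1,\pi_2\colon Z\to X$, of degrees $d_1$ and $d_2$. By \eqref{eq:markov}, the fibre product $Z\times_X\dots\times_XZ$ of $j$ factors is irreducible, with normalization $Z_j$. So the finite datum $(\pi_1,\pi_2)$ allows one to compute in $\k$. It is the input of our algorithms. After enlarging $K_0$, we may always assume that a given matrix $A$ has entries in $C(Z)$.

\begin{ex}\label{ex:landen}
Let $a\in C^*$ and $X=Z=\PP^1$, with $\pi_1(t)=t^2$ and $\pi_2(t)=at/(1+t^2)$. Thus $\phi(z)=a\sqrt z/(1+z)$, and $a=2$ is Landen's transformation. The extension $K_{[0,j]}/K_0$ is ramified of index $2^j$ at $z=0$, so $C(z)$ is a presentation. An element fixed by $\phi$ lies in $C(z)$ by the next lemma. Comparing orders at $t=0$ shows that it is constant.
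\end{ex}

\begin{lem}\label{lem:window}
Let $A\in\GL_n(C(Z))$ and $k\geq1$. Every $s\in\PP^{n-1}(\k)$ with $\phi^k(s)=A_{[k]}s$ is defined over $K_0$.
\end{lem}

\begin{proof}
Suppose that $s$ is defined over $K_{[-j,j]}$, where $k$ divides $j$. The formula $s=A_{[j]}^{-1}\phi^j(s)$ shows that $s$ is defined over $K_{[0,2j]}$. The formula $s=\phi^{-j}(A_{[j]})\phi^{-j}(s)$ shows that it is defined over $K_{[-2j,0]}$. By \eqref{eq:markov}, these two fields intersect in $K_0$.
\end{proof}

The invariant lines of $[A]$ are therefore the maps $s\colon X\to\PP^{n-1}$ such that $s\circ\pi_2=A\,(s\circ\pi_1)$.

The lemma also lets us enumerate the finite extensions of $\k$. Take a presentation $K_0$ of $(\k,\phi^m)$ and a finite field extension $K_0'$ of $K_0$. Take a ring automorphism $\psi$ of $\k\otimes_{K_0}K_0'$ that extends $\phi^m$ and whose matrix in a $K_0$-basis has entries in $K_0\phi^m(K_0)$. Every idempotent is fixed by a power of $\psi$, so it lies in $K_0'$ by Lemma~\ref{lem:window}. Hence $\k\otimes_{K_0}K_0'$ is a field, and $K_0'$ is a presentation of it. Every finite extension arises in this way for $K_0$ large enough.

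\subsection{Effective tools}\label{sec:tools}
We freely use the standard algorithms for ideals, for curves and their Jacobians, and for quantifier elimination over $C$ and over the real algebraic numbers. Heights can be computed to any precision. The linear relations between finitely many points of $C^*$, or of an abelian variety over $C$, can be computed \cite{Mas88}.

We also need two effective results. Let $q\in C$ have modulus one and not be a root of unity.
\begin{itemize}
\item (Baker \cite[Chapter~3]{Bak75}) For $\zeta\in C$, one can compute $\nu\geq1$ such that $|q^i-\zeta|\geq(2i)^{-\nu}$ whenever $i\geq1$ and $q^i\neq\zeta$.
\item (Siegel \cite{Sie42}, see \cite[II.6]{CG93}) For a holomorphic germ $g(t)=qt+\cdots$, there is a convergent series $\Theta(\tau)=\tau+\cdots$ with $g(\Theta(\tau))=\Theta(q\tau)$. Given Baker's inequality and a bound for $g$ on a disc, the proof yields a disc on which $\Theta$ converges and a bound for $\Theta$ there.
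\end{itemize}

\section{Tame difference fields}\label{sec:tame}

\subsection{Cycles, line bundles and measures}
A \emph{cycle} of length $j\geq1$ is a sequence $z_1,\dots,z_j\in Z(\C)$ with $\pi_2(z_i)=\pi_1(z_{i+1})$, the indices being taken modulo $j$. Its \emph{base point} is $\pi_1(z_1)$. Since $\phi^j\neq\mathrm{id}$ on $K_0$, there are finitely many cycles of each length, and they are defined over $C$.

An \emph{equivariant bundle} is a line bundle $L$ on $X$ with an isomorphism $\iota\colon\pi_1^*L\to\pi_2^*L$. Its \emph{monodromy} along a cycle $\gamma$ is the scalar $\rho_\gamma=\iota_{z_j}\circ\dots\circ\iota_{z_1}$. A probability measure $\mu$ on $X(\C)$ is \emph{invariant} if $\pi_1^*\mu=\pi_2^*\mu$. Its support $M$ then satisfies $\pi_1^{-1}(M)=\pi_2^{-1}(M)$. In particular, $M$ contains a cycle if it is finite. We put
$$\Psi=\pi_2^*-\pi_1^*\colon\Pic(X)\to\Pic(Z).$$

\begin{lem}\label{lem:ample}
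If there is an ample equivariant bundle, then $d_1=d_2$, the kernel of $\Psi$ on $J_X$ is finite, and there is a cycle.
\end{lem}

\begin{proof}
Let $\Delta$ be a divisor of degree $\delta>0$ with $\pi_1^*\Delta\sim\pi_2^*\Delta$. Taking degrees gives $d_1=d_2=d$. Suppose that $\Psi$ kills a nonzero abelian subvariety of $J_X$. By duality there is a nonconstant map $p$ from $X$ to an abelian variety such that $p\circ\pi_2-p\circ\pi_1$ is a constant $b$. Summing $p\circ\pi_1$ over the two equivalent divisors gives $d\delta b=0$. So the nonconstant map $d\delta p$ is invariant under $\phi$, which contradicts $\k^\phi=C$.

Suppose now that there is no cycle. Let $T=\pi_{1*}\pi_2^*$ act on $H^1(X,\C)$. The Lefschetz formula for $Z_j$ gives $\operatorname{tr}T^j=2d^j$ for all $j\geq1$. Hence $T\eta=d\eta$ for some holomorphic form $\eta\neq0$. Then
$$\langle\pi_2^*\eta,\pi_1^*\eta\rangle=d\|\eta\|^2=\|\pi_1^*\eta\|^2=\|\pi_2^*\eta\|^2,$$
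so $\pi_1^*\eta=\pi_2^*\eta$. The differential of $\Psi$ on $J_X$ is thus not injective, which contradicts the first part.
\end{proof}

\subsection{Changing the field}

\begin{lem}\label{lem:transfer}
Let $K_0$ be a presentation of $\k$, and let $K_0'$ be a presentation of an extension $(\k',\psi)$. If \textup{(W1)}, respectively \textup{(W2)}, holds for $K_0'$, then it holds for $K_0$.
\end{lem}

\begin{proof}
Write $X'=X_{K_0'}$. Below, $F$ ranges over the finitely generated subfields other than $C$.

\emph{Descent.} Let $\mu$ be an invariant measure on $X'$, or an element of degree one of $\Pic(X')\otimes\Q$ killed by $\Psi$. Both kinds of objects can be pushed forward and pulled back. We rescale pull-backs so that they keep mass, or degree, one. If $F_1$ and $F_2$ are linearly disjoint over $F_0$, then pulling back from $F_1$ to $F_1F_2$ and pushing forward to $F_2$ is the same as pushing forward to $F_0$ and pulling back to $F_2$. We call this rule base change.

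For $F\subset\k'$, define $\mu_F$ by pulling $\mu$ back to $FK_0'$ and pushing it forward to $F$. This family is compatible with push-forwards and is invariant under $\psi$. Choose $F_0\subset\k$ such that $F_0K_0'$ and $\k$ are linearly disjoint over $F_0$. By base change, $\mu_F$ is pulled back from $F_0$ whenever $F_0\subset F\subset\k$.

Restrict the family to $\k$, and let $(\nu_F)$ be the average of its translates by $1,\phi,\dots,\phi^{m-1}$. The new family is invariant under $\phi$ and is pulled back from some $K_{[-j,j]}$. It is therefore pulled back both from $K_{[-2j,0]}$ and from $K_{[0,2j]}$. By \eqref{eq:markov} and base change, it is pulled back from $K_0$, and hence also from $K_1$. So $\nu=\nu_{K_0}$ satisfies $\pi_1^*\nu=\pi_2^*\nu$.

\emph{Lifting cycles.} Call a point of the compact space $\varprojlim_{F\subset\k}X_F(\C)$ a place of $\k$. By \eqref{eq:markov}, a cycle of $X$ repeated indefinitely is traced by the $\phi$-orbit of a place $v$. Let $v'$ be a place of $\k'$ above $v$. The $\psi$-orbit of $v'$ has finitely many images in $X$, and hence finitely many in $X'$. So it traces a cycle of $X'$ lying above a repetition of the given cycle.

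\emph{Condition \textup{(W2)}.} Suppose that the support of $\nu$ contains a cycle. The place $v$ lies in the support of the family $(\nu_F)$, because that family is pulled back from $X$. After translating $v$, we may therefore choose $v'$ in the support of $(\mu_F)$. This gives a cycle in the support of $\mu$.

\emph{Condition \textup{(W1)}.} This condition is preserved when $K_0'$ is replaced by some $K'_{[a,b]}$, so we may assume that $K_{[0,m]}\subset K_0'$. The descent gives an ample equivariant bundle $(L,\iota)$ on $X$. Its pull-back to $X'$ is ample and equivariant. By Lemma~\ref{lem:ample}, it has a positive power in common with the bundle provided by (W1), and the two isomorphisms on this power differ by a scalar. After rescaling $\iota$, all monodromies on $X'$ are therefore roots of unity. Since cycles lift, the same holds on $X$.
\end{proof}

Thus the following definition does not depend on the presentation, and every extension of a tame field is tame.

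\begin{defn}
The field $\k$ is \emph{wild} if \textup{(W1)} and \textup{(W2)} both hold, and \emph{tame} otherwise.
\end{defn}

\subsection{Fields that are tame}
By Lemma~\ref{lem:ample}, if $\k$ is wild, the support of the measure in (W2) is infinite and different from $X(\C)$.

\begin{prop}\label{prop:tame}
The field $\k$ is tame in each of the following cases, and so are its extensions.
\begin{enumerate}
\item One has $d_1\neq d_2$, or there is no invariant measure.
\item The field $\k$ is generated by the function field $F$ of a curve, with $\phi(F)\subset F$.
\item The field $\k$ is generated by the function field of the compactification of $\Gamma\backslash\mathcal U$, and $\phi(f)=f\circ g$. Here $\mathcal U$ is the upper half-plane and $\Gamma$ a lattice in $\mathrm{PSL}_2(\mathbb R)$, or $\mathcal U=\C$ and $\Gamma$ a lattice of translations, and $g\in\operatorname{Aut}(\mathcal U)$ commensurates $\Gamma$.
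\item There is a nonzero effective divisor $\Delta$ with $\pi_1^*\Delta=\pi_2^*\Delta$.
\item There are $z\in\k\setminus C$ and nonconstant $P,Q\in C[T]$ with $P(z)=Q(\phi(z))$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) is clear.

(2) The field $F$ is a presentation with $d_1=1$. By (1) we may assume that $\phi$ is an automorphism of the curve. It has infinite order, so we are in Case S, Q or E. In Case S, the only invariant measure is the Dirac mass at the fixed point $\infty$, so (W2) fails. In Case Q, the monodromies of $\mathcal O(\delta)$ at $0$ and $\infty$ have ratio $q^{\pm\delta}$, so (W1) fails. In Case E, the map $\Psi$ vanishes on $J_X$, so (W1) fails by Lemma~\ref{lem:ample}.

(3) After intersecting finitely many conjugates of $\Gamma$, we may assume that $\Gamma\backslash\mathcal U$ gives a presentation. Suppose that $\mathcal U$ is the half-plane. No power of $g$ lies in $\Gamma$, so $\langle\Gamma,g\rangle$ is not discrete. The Lie algebra of its closure is normalized by the Zariski dense group $\Gamma$, so $\langle\Gamma,g\rangle$ is dense. The support of an invariant measure is then either a set of cusps or all of $X(\C)$, and $\k$ is tame.

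Suppose that $\mathcal U=\C$ and $g(u)=au+b$. If $|a|\neq1$ or $a=1$, then (1) or (2) applies. Otherwise $a$ is not a root of unity, since $g$ has infinite order. The group $\sum_ia^i\Gamma$ is then dense in $\C$, and we conclude as before.

(4) Suppose that $\mu$ satisfies (W2). The support $S$ of $\Delta$ is finite and invariant, so it is disjoint from the support of $\mu$. Solve $dd^cu=(\deg\Delta)\mu-\Delta$. The function $u\circ\pi_2-u\circ\pi_1$ is harmonic, hence constant. Near $S$ we have $u=-\log|F|$, where $F$ is holomorphic with divisor $\Delta$. So near each of the finitely many points $z\in Z$ above $S$, we have $F\circ\pi_2=\kappa_z\,F\circ\pi_1$ for some constant $\kappa_z$.

Let $x$ be close enough to $S$, and let $y$ be the end of a path of length $j$ starting at $x$. Then $F(y)/F(x)$ is a product of $j$ of the constants $\kappa_z$. The number of such $y$, and hence $[K_0K_j:K_0]$, is bounded by a polynomial in $j$. Chatzidakis and Hrushovski \cite[Theorem~1.8 and Proposition~1.10(4)]{CH12} prove that if $[K_0K_j:K_0]^{1/j}\to1$, then $\k$ contains a finitely generated field $F_0\neq C$ with $\phi(F_0)\subset F_0$. So $\k$ is tame by (2).

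(5) Take a presentation containing $z$, and let $\Delta$ be the polar divisor of $z$. Then $(\deg P)\,\pi_1^*\Delta=(\deg Q)\,\pi_2^*\Delta$, so (1) or (4) applies.
\end{proof}

\begin{ex}\label{ex:tame}
In Example~\ref{ex:landen}, the map $(t^2,1)\mapsto(at,1+t^2)$ makes $\mathcal O(-1)$ equivariant. The cycles of length one are $t=0$, with monodromy $1$, and the roots of $t^3+t=a$, with monodromy $a/t$. If the last three all had modulus one, the roots would lie on the unit circle and have sum zero. They would form an equilateral triangle, which is impossible because the coefficient of $t$ is not zero. So \textup{(W1)} fails, and the field is tame for every $a$.
\end{ex}

\section{Invariant lines near a cycle}\label{sec:local}

Fix $A\in\GL_n(C(Z))$. A \emph{lift} of a holomorphic map $s$ to $\PP^{n-1}$ is a local holomorphic map $w$ to $\C^n\setminus\{0\}$ that represents it. The \emph{area measure} $\mu_s=dd^c\log\|w\|$ does not depend on the lift. For $s\colon X\to\PP^{n-1}$, its total mass is $\deg s$.

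\begin{defn}
An \emph{estimate} is a pair $(f,b)$, where $f$ is a continuous semialgebraic function on $X(\C)$ and $b\in\Q$, such that $\int f\,d\mu_s\leq b$ for every invariant line $s$ of $[A]$.
\end{defn}

Semialgebraic functions are always defined over the real algebraic numbers. The goal of this section is the following result.

\begin{prop}\label{prop:local}
Given a cycle with base point $x$, one can enumerate a family of estimates $(f,b)$ with the following property. If $\mu$ is an invariant measure and $\int f\,d\mu\leq0$ for all these $f$, then $x$ is not in the support of $\mu$.
\end{prop}

Choose a point of $Z_j$ above the cycle. Choose algebraic local coordinates, $t$ at this point and $u$ at $x$. The first and last projections $Z_j\to X$ become two distinct nonzero series $\alpha(t)$ and $\beta(t)$ vanishing at $0$. With $B=A_{[j]}$, a lift $w$ of an invariant line satisfies
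\begin{equation}\label{eq:local}
B(t)\,w(\alpha(t))=\lambda(t)\,w(\beta(t))
\end{equation}
for some meromorphic germ $\lambda$.

\subsection{Formal types}
Let $\kappa=\ord(\beta-\alpha)$. Consider a formal solution of \eqref{eq:local}, with $w\in\C[[u]]^n$, $w(0)\neq0$ and $\lambda\in\C((t))^*$. Write
$$\lambda=c\,t^m\exp(\ell_1t+\ell_2t^2+\cdots).$$
The \emph{type} of the solution is $(m,c,\ell_1,\dots,\ell_{\kappa-1})$.

\begin{lem}\label{lem:types}
One can compute a finite set, defined over $C$, that contains all the types.
\end{lem}

\begin{proof}
We first show that solutions $w_i$ of distinct types are linearly independent over $\C((u))$. Suppose that $\sum f_iw_i=0$ is a minimal relation. By \eqref{eq:local}, both $(f_i\circ\beta)_i$ and $(\lambda_i\,f_i\circ\alpha)_i$ are relations between the $w_i\circ\beta$, so they are proportional. Since $w_i(0)\neq0$, the least order of the $f_i$ is attained at two indices $i$ and $k$. Then $f=f_i/f_k$ is a unit, and
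$$\lambda_i/\lambda_k=(f\circ\beta)/(f\circ\alpha)\equiv1\pmod{t^\kappa}.$$
So two types coincide, a contradiction. Hence there are at most $n$ types.

We have $\ord B\leq m\leq-\ord B^{-1}$. Fix such an $m$. Let $\Sigma_k$ be the set of types of the pairs $(w,\lambda)$ that satisfy \eqref{eq:local} modulo $t^k$. These sets are constructible over $C$, computable and decreasing. Suppose that they are all infinite. Then the countably many polynomial conditions saying that $(w,\lambda)$ is a solution whose type is not defined over $C$ are finitely satisfiable. Since $\C$ is uncountable and algebraically closed, they are satisfiable. Conjugating by $\operatorname{Aut}(\C/C)$ gives infinitely many types, which is absurd. So we compute the $\Sigma_k$ until one of them is finite.
\end{proof}

After exchanging $\alpha$ and $\beta$ and inverting $B$ if necessary, we may assume that $\alpha=t^e$ and $\lim_{t\to0}|\beta(t)/t^e|\leq1$.

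\subsection{The contracting case}

\begin{lem}\label{lem:contract}
If $\lim|\beta(t)/t^e|<1$, one can compute a disc around $x$ and a bound for its $\mu_s$-mass, valid for all invariant lines $s$.
\end{lem}

\begin{proof}
Choose a small $R>0$ and $\theta<1$ such that, on $|t|\leq R$, we have $|\beta|\leq\theta R^e$ and $B^{\pm1}$ has no pole except at $0$. Take a lift $w$ on $|u|\leq R^e$. Let $I(r)$ be the mean of the subharmonic function $\log\|w\|$ on $|u|=r$. The function $\lambda/t^m$ is holomorphic and has no zero on $|t|\leq R$, so the mean of $\log|\lambda|$ on $|t|=R$ is $\log|cR^m|$. By Littlewood's subordination principle, the mean of $\log\|w\circ\beta\|$ on this circle is at most $I(\theta R^e)$. Hence \eqref{eq:local} gives
$$I(R^e)-I(\theta R^e)\leq\log|cR^m|+\max_{|t|=R}\log\|B^{-1}\|.$$
By Jensen's formula, the left side is at least $\log(1/\theta)\,\mu_s(|u|\leq\theta R^e)$. The right side is bounded by Lemma~\ref{lem:types}.
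\end{proof}

In the remaining cases we have $\beta=\alpha\circ g$, where $g(t)=qt+\cdots$ is an algebraic germ with $|q|=1$. This germ has infinite order. Indeed, if $g^k=\mathrm{id}$, then $t\mapsto(t,g(t),\dots,g^{k-1}(t))$ lifts to an arc in $Z_{kj}$ on which the first and last projections agree. Since $Z_{kj}$ is irreducible, this would give $\phi^{kj}=\mathrm{id}$ on $K_0$.

We now work with $\sigma=s\circ\alpha$, whose area measure is $\alpha^*\mu_s$. It satisfies $\sigma\circ g=B\sigma$. From here on $w$ denotes a lift of $\sigma$, and we use Lemma~\ref{lem:types} with $(t,g)$ in place of $(\alpha,\beta)$.

\subsection{The rotation case}
The next proof is a small divisor argument of the kind used for $q$-difference equations with $|q|=1$, see \cite{DiV09}.

\begin{lem}\label{lem:rotation}
If $q$ is not a root of unity, the conclusion of Lemma~\ref{lem:contract} holds.
\end{lem}

\begin{proof}
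Since $q^k\neq1$ for all $k\geq1$, there is a formal unit $f$ with $(f\circ g)/f=\lambda/(ct^m)$. Then $W=fw$ satisfies $W\circ g=c^{-1}t^{-m}BW$. By Lemma~\ref{lem:types}, we may fix $c$ and $m$. For each $i$ we have $W\circ g^i=B_iW$, with a known matrix $B_i$ of algebraic germs. A linear relation between $B_0,\dots,B_{n^2}$ gives an equation $\sum_ia_i\,W\circ g^i=0$. We may assume that the $a_i$ are holomorphic and do not all vanish at $0$.

Put $V=W\circ\Theta=\sum_kV_k\tau^k$, with $\Theta$ as in Section~\ref{sec:tools}. Write $\sum_ia_i(\Theta(\tau))T^i=\sum_lP_l(T)\tau^l$. Then $P_0\in C[T]$ is nonzero, and
$$P_0(q^k)V_k=-\sum_{l\geq1}P_l(q^{k-l})V_{k-l}.$$
We can compute $R\geq1$ such that $|P_l|\leq R^l$ on the unit circle for all $l\geq1$. Using heights, we can compute $k_0$ such that $P_0(q^k)\neq0$ for $k>k_0$. Let $M=\max_{k\leq k_0}\|V_k\|$. By induction,
\begin{equation}\label{eq:smalldiv}
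\|V_k\|\leq M(2R)^k\prod_{k_0<i\leq k}\max\bigl(1,|P_0(q^i)|^{-1}\bigr).
\end{equation}

Let $\zeta$ be a root of $P_0$, and let $\nu$ be a Baker exponent for both $\zeta$ and $1$. Two indices $i$ with $|q^i-\zeta|\leq\varepsilon$ differ by at least $\frac12(2\varepsilon)^{-1/\nu}$. So there are at most $1+2k(2\varepsilon)^{1/\nu}$ of them in $(k_0,k]$, and none if $\varepsilon<(2k)^{-\nu}$. Put $\varepsilon=\exp(-y)$ and integrate over $y\geq0$. We obtain
$$\sum_{k_0<i\leq k}\log^+|q^i-\zeta|^{-1}\leq\nu\log(2k)+4\nu k.$$
Thus \eqref{eq:smalldiv} gives $\|V_k\|\leq MR_1^k$ for a computable $R_1\geq1$. We take $R_1$ so large that $\Theta$ is defined and injective on $|\tau|\leq r=1/(2R_1)$.

The series $V$ converges on this disc and represents $\sigma\circ\Theta$. The function $v=\log(\|V\|/2M)$ is subharmonic and nonpositive there. By Cauchy's inequality, there is a point $\tau_0$ with $|\tau_0|=r/2$ and $\|V(\tau_0)\|\geq M(r/2)^{k_0}$. The Green function of the disc with pole $\tau_0$ is at least $\log(5/4)$ on $|\tau|\leq r/2$. The Riesz formula therefore gives
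$$\log(5/4)\int_{|\tau|\leq r/2}dd^cv\leq-v(\tau_0)\leq\log2+k_0\log(2/r).$$
Since $dd^cv\geq\Theta^*\mu_\sigma$, this is the required bound.
\end{proof}

\subsection{The parabolic case}
Suppose that $q$ is a root of unity. After replacing $g$ by an iterate, and $B$ by the corresponding product, we have $g(t)=t+at^{r+1}+\cdots$ with $a\neq0$. Let $\chi$ be a semialgebraic $C^2$ function, equal to $1$ near $0$ and supported in a small disc. Put
$$\varphi=\chi\,\re\frac1{rat^r},\qquad f_\chi=\varphi\circ g^{-1}-\varphi.$$
The function $f_\chi$ extends continuously to $0$, with $f_\chi(0)=1$.

\begin{lem}\label{lem:parabolic}
One can compute $b$ such that $(\alpha_*f_\chi,b)$ is an estimate.
\end{lem}

\begin{proof}
Let $\Lambda$ be a linear form of norm one with $\Lambda(w(0))\neq0$, and let $\Delta_\Lambda$ be the divisor of $\Lambda(w)$. The function
$$F_\Lambda=\frac{\Lambda(Bw)}{ct^m\Lambda(w)}=\frac{\lambda}{ct^m}\cdot\frac{\Lambda(w\circ g)}{\Lambda(w)}$$
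has divisor $g^*\Delta_\Lambda-\Delta_\Lambda$. Near $0$, we have $\log F_\Lambda=\ell_1t+\dots+\ell_rt^r+O(t^{r+1})$. Green's formula gives
$$\int f_\chi\,d\Delta_\Lambda=\sum_p\ord_p(F_\Lambda)\varphi(p)=\int_{t\neq0}\log|F_\Lambda|\,dd^c\varphi-\re(\ell_r/a).$$
Now average over $\Lambda$ with respect to the unitarily invariant measure. The average of $\log|\Lambda(v)|$ is $\log\|v\|$ plus a constant, so the average of $\Delta_\Lambda$ is $\mu_\sigma$. Hence
$$\int f_\chi\,d\mu_\sigma=\int_{t\neq0}\log\frac{\|Bw\|}{|ct^m|\,\|w\|}\,dd^c\varphi-\re(\ell_r/a).$$
Away from $0$, the form $dd^c\varphi$ is supported in a compact annulus on which $B^{\pm1}$ is bounded. Since $\kappa=r+1$, Lemma~\ref{lem:types} leaves finitely many values for $(m,c,\ell_r)$. So the right side has a computable bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
In the contracting and rotation cases, we take a single function $f\geq0$ with $f(x)>0$, supported in the disc given by Lemma~\ref{lem:contract} or Lemma~\ref{lem:rotation}.

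In the parabolic case we take all the estimates of Lemma~\ref{lem:parabolic}. The finite measure $\alpha^*\mu$ is invariant under $g$ near $0$. By the Leau--Fatou flower theorem \cite[II.5]{CG93}, every point of a punctured disc has a neighbourhood whose forward or backward iterates are disjoint and remain near $0$. So $\alpha^*\mu$ vanishes on this punctured disc. For $\chi$ with small enough support, the inequality $\int f_\chi\,d(\alpha^*\mu)\leq0$ then shows that there is no mass at $0$ either.
\end{proof}

\section{The degree of the invariant lines}\label{sec:degree}

Let $s$ be an invariant line of degree $N$, and let $L_s=s^*\mathcal O(-1)$. The matrix $A$ induces a meromorphic isomorphism $\pi_1^*L_s\to\pi_2^*L_s$. Its divisor $D_s$ satisfies
$$\ord_zA\leq D_s(z)\leq-\ord_zA^{-1}\qquad(z\in Z).$$
So $D_s$ lies in a computable finite set, and
\begin{equation}\label{eq:pic}
\Psi(L_s)=\mathcal O(D_s).
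\end{equation}

\begin{prop}\label{prop:W2}
There is a procedure that returns a bound for the degree of the invariant lines if it stops, and that stops if \textup{(W2)} fails.
\end{prop}

\begin{proof}
Let $w$ be a local lift of $s\circ\pi_1$. The function $v_s=\log(\|Aw\|/\|w\|)$ is defined globally on $Z$ and satisfies
$$dd^cv_s=\pi_2^*\mu_s-\pi_1^*\mu_s+D_s,\qquad|v_s|\leq\log^+\|A\|+\log^+\|A^{-1}\|.$$
Embed $Z(\C)$ in a real affine space, and let $\varphi$ be a polynomial function with rational coefficients. Then
$$\int(\pi_{2*}\varphi-\pi_{1*}\varphi)\,d\mu_s=\int v_s\,dd^c\varphi-\int\varphi\,dD_s.$$
The majorant of $|v_s|$ is known and has only logarithmic singularities, so the right side has a computable bound. This gives an estimate for each $\varphi$.

We enumerate these estimates together with those of Proposition~\ref{prop:local} for all cycles. We search for finitely many of them, $(f_i,b_i)$, with repetitions allowed, such that $\sum f_i\geq1$ on $X(\C)$. This inequality is decidable, and it implies $N\leq\sum b_i$.

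Suppose that the search never ends. Then the convex cone generated by the enumerated functions contains no strictly positive function. By the Hahn--Banach theorem, there is a probability measure $\mu$ with $\int f\,d\mu\leq0$ for all of them. The functions $\pm\varphi$ are dense in the continuous functions on $Z(\C)$, so $\mu$ is invariant. By Proposition~\ref{prop:local}, its support meets no cycle. Thus (W2) holds.
\end{proof}

\begin{prop}\label{prop:W1}
There is a procedure that returns a bound for the degree of the invariant lines if it stops, and that stops if \textup{(W1)} fails.
\end{prop}

\begin{proof}
If $d_1\neq d_2$, then \eqref{eq:pic} gives $N(d_1-d_2)=\deg D_s$, and we are done. Otherwise we run two searches in parallel.

For the first search, fix $x_0\in X(C)$, and let $\xi$ be the image of $\Psi(x_0)$ in the abelian variety $J_Z/\Psi(J_X)$. By \eqref{eq:pic}, the image of $D_s$ there is $-N\xi$. We approximate the N\'eron--Tate height $\hat h(\xi)$. If it is found to be positive, then $N^2=\hat h(D_s)/\hat h(\xi)$ is bounded. This happens unless $\xi$ is torsion, that is, unless there is an ample equivariant bundle.

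The second search looks for an ample equivariant bundle $(L,\iota)$ and two cycles $\gamma,\gamma'$ of the same length such that $\rho_\gamma/\rho_{\gamma'}$ is not a root of unity. It succeeds if an ample equivariant bundle exists and (W1) fails. Indeed, two cycles can be repeated until they have the same length. If all the resulting ratios were roots of unity, a rescaling of $\iota$ would satisfy (W1).

Suppose that it succeeds, and let $\delta=\deg L$. The bundle $M=L_s^{\delta}\otimes L^N$ has degree zero and satisfies $\Psi(M)=\mathcal O(\delta D_s)$. By Lemma~\ref{lem:ample}, it lies in a computable finite set. The meromorphic isomorphism $\pi_1^*M\to\pi_2^*M$ induced by $A$ and $\iota$ has divisor $\delta D_s$. It is therefore determined by $M$ and $D_s$ up to a scalar.

Compose this isomorphism along $\gamma$, and expand the result in the parameter $t$ of Section~\ref{sec:local}. The leading coefficient is $c_\gamma^\delta\rho_\gamma^N$, where $c_\gamma$ is the leading coefficient of $\lambda$ in \eqref{eq:local}. Do the same along $\gamma'$. The unknown scalar cancels in the ratio, because the two cycles have the same length. So
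$$(c_\gamma/c_{\gamma'})^\delta\,(\rho_\gamma/\rho_{\gamma'})^N$$
lies in a computable finite subset of $C^*$. By Lemma~\ref{lem:types}, so do $c_\gamma$ and $c_{\gamma'}$. Since $\rho_\gamma/\rho_{\gamma'}$ has positive height, $N$ is bounded.
\end{proof}

\begin{thm}\label{thm:degree}
Let $\k$ be tame and $A\in\GL_n(C(Z))$. One can compute a bound for the degree of all the invariant lines of $[A]$, and a constructible set that parametrizes them.
\end{thm}

\begin{proof}
Run the two procedures in parallel to obtain a bound $N_0$. Let $g_X$ be the genus of $X$. By the Riemann--Roch theorem, a map of degree at most $N_0$ has homogeneous coordinates in $H^0(X,\mathcal O((N_0+g_X)x_0))$. Invariance is a system of quadratic equations on these coordinates.
\end{proof}

\begin{ex}\label{ex:group}
Take $a=2$ in Example~\ref{ex:landen}, and let $A=\left(\begin{smallmatrix}0&1\\-1&z\end{smallmatrix}\right)$ be the companion matrix of $\phi^2(y)-z\phi(y)+y=0$. Let $s$ be an invariant line of $\Sym^kA$, where $k\geq1$. The divisor $D_s$ has degree zero and is supported at $t=\infty$, so it vanishes. By Example~\ref{ex:tame}, the monodromies of $L_s=\mathcal O(-N)$ at $t=0$ and $t=1$ are $c$ and $2^Nc$ for some $c$. They are eigenvalues of $\Sym^kA$ at $z=0$ and $z=1$, hence roots of unity. So $N=0$.

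A constant $s$ would be fixed by all the values of $A$. These generate $\SL_2(C)$, so there is no such $s$. Every proper closed subgroup of $\SL_2(C)$ fixes a line in some $\Sym^k$ with $k\geq1$. Hence the Galois group is $\SL_2(C)$.
\end{ex}

\section{Galois groups of diagonal systems}\label{sec:diag}

\begin{prop}\label{prop:diag}
Let $\k$ be tame and $a_1,\dots,a_r\in C(Z)^*$. One can decide whether there are $e\in\Z^r\setminus\{0\}$ and $y\in\k^*$ such that $\prod a_i^{e_i}=\phi(y)/y$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:window}, applied to $(y:1)$, shows that such a $y$ lies in $C(X)$. Fix $z\in C(X)\setminus C$, and put $\partial=d/dz$ and $\theta=\partial(\phi(z))$. Then $\partial\phi=\theta\phi\partial$, so $\eta=\partial y/y$ satisfies
\begin{equation}\label{eq:dlog}
\theta\phi(\eta)=\eta+\sum_ie_i\,\partial a_i/a_i.
\end{equation}
The solutions $(\eta,e)\in C(X)\times C^r$ of \eqref{eq:dlog} form a vector space of dimension at most $r+1$. For each of them, $(\eta:e_1:\dots:e_r:1)$ is an invariant line of one fixed system, and its degree is that of $\eta$. By Theorem~\ref{thm:degree}, we can compute a basis of this space.

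Let $S\subset X$ be the finite set of poles of the forms $\eta\,dz$, where $\eta$ runs through the basis. All zeros and poles of $y$ lie in $S$. By computing relations in $J_X$, we find generators $y_1,\dots,y_k$, modulo constants, of the group of functions whose divisor is supported in $S$. It remains to compute the multiplicative relations between the $a_i$ and the $\phi(y_l)/y_l$ in $C(Z)^*$. Taking divisors reduces this to multiplicative relations in $C^*$.
\end{proof}

\section{Galois groups of systems of arbitrary order}\label{sec:general}

\subsection{Testing a connected group}
Let $H\subset\GL_n(C)$ be a connected algebraic group with Lie algebra $\mathfrak h$. The quotient $H/[H,H]$ is a product of copies of $\mathbb G_m$ and $\mathbb G_a$. By search, we find characters $\chi_1,\dots,\chi_r$ and additive characters $\eta_1,\dots,\eta_k$ whose differentials together form a basis of the dual of $\mathfrak h/[\mathfrak h,\mathfrak h]$. The $\chi_i$ generate a subgroup of finite index of the character group. The $\eta_i$ span the additive characters.

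By Jordan's theorem, there is an explicit $J$ such that every finite subgroup of $\GL_{\dim H}(C)$ has an abelian subgroup of index at most $J$. Consider the three representations
$$W_1=\mathfrak h,\qquad W_2=\Sym^{J!}\mathfrak h,\qquad W_3=\langle1,\eta_1,\dots,\eta_k\rangle,$$
where $H$ acts on $W_3$ by translation.

\begin{lem}\label{lem:group}
Let $G\subset H$ be a closed subgroup. Suppose that no nontrivial monomial in the $\chi_i$ is trivial on $G$. Suppose also that every $G$-stable subspace of $W_1$, $W_2$ or $W_3$ is $H$-stable. Then $G=H$.
\end{lem}

\begin{proof}
The Lie algebra of $G$ is $H$-stable, so $G^0$ is normal in $H$. If $G^0\neq H$, then $H/G^0$ has a quotient $\overline H$ that is $\mathbb G_m$, $\mathbb G_a$ or a simple adjoint group. The image of $G$ in $\overline H$ is finite.

The first hypothesis excludes $\mathbb G_m$. If $\overline H=\mathbb G_a$, some nonzero additive character vanishes on $G$. It spans a line of $W_3$ that is $G$-stable but not $H$-stable.

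Suppose that $\overline H$ is simple, with Lie algebra $\overline{\mathfrak h}$. By Jordan's theorem, some line of $\overline{\mathfrak h}$ has a $G$-orbit with at most $J$ elements. A power of the product of these lines is a $G$-stable line in $\Sym^{J!}\overline{\mathfrak h}$. This space is a quotient of $W_2$, so the line is $H$-stable. Since $H$ is connected, it then fixes each linear factor. This contradicts the irreducibility of $\overline{\mathfrak h}$.
\end{proof}

\begin{prop}\label{prop:test}
Let $\k$ be tame, $H$ connected and $A\in H(\k)$. One can decide whether the Galois group of $[A]$ is $H$.
\end{prop}

\begin{proof}
We test two conditions. The first is that no nontrivial monomial in the $\chi_i(A)$ has the form $\phi(y)/y$. It is decidable by Proposition~\ref{prop:diag}. The second is that, in every exterior power of $W_1$, $W_2$ and $W_3$, all the invariant lines of the system induced by $A$ are constant and $H$-stable. It is decidable by Theorem~\ref{thm:degree}.

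By (F2) and (F3), both conditions hold if $G=H$. Conversely, they imply the hypotheses of Lemma~\ref{lem:group}, because a subspace is stable exactly when its top exterior power is.
\end{proof}

\subsection{Summary}

\begin{thm}\label{thm:main}
There is an algorithm which, given a presentation of a tame field $\k$ and $A\in\GL_n(\k)$, returns a maximal difference ideal $\mathfrak m$ of $\Rb$ and the Galois group $G$ of $[A]$.
\end{thm}

\begin{proof}
The algorithm has three steps.
\begin{enumerate}
\item Enumerate the finite extensions $(\k',\psi)$, the matrices $T\in\GL_n(\k')$ and the connected groups $H$ such that $A'=\psi(T)A_{[m]}T^{-1}$ lies in $H(\k')$. For each of them, decide whether the Galois group of $[A']$ is $H$. Stop at the first positive answer.
\item Let $\mathfrak p\subset\Rb$ be the contraction of the ideal of $T^{-1}H\subset\GL_{n,\k'}$. Compute $\mathfrak m=\bigcap_{i<m}\phi^i(\mathfrak p)$.
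\item Compute the stabilizer of $\mathfrak m$ in $\GL_n(C)$.
\end{enumerate}
Every $\k'$ is tame by Lemma~\ref{lem:transfer}, so each test in the first step terminates by Proposition~\ref{prop:test}. By Lemma~\ref{lem:connected}, some answer is positive, and then $\dim H=\dim G$.

The ideal $\mathfrak p$ is prime, has dimension $\dim G$, and is stable under $\phi^m$. So $\mathfrak m$ is a radical difference ideal whose components are permuted transitively by $\phi$. By (F1), a maximal difference ideal containing $\mathfrak m$ has dimension $\dim G$. Its zero set therefore contains one of these components, and hence all of them. Thus $\mathfrak m$ is maximal, and its stabilizer is $G$. The last two steps are Gr\"obner basis computations over a finitely generated subfield of $\k$.
\end{proof}

\end{document}
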